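\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\Proof{\noindent{\bf Proof\ \ }}
\def\qed{\hfill$\Box$\bigskip}
\def\CC{{\cal C}}\def\EE{{\cal E}}\def\PP{{\cal P}}\def\QQ{{\cal Q}}
\def\ka{\kappa}\def\ga{\gamma}\def\Ga{\Gamma}\def\De{\Delta}
\def\La{\Lambda}\def\ep{\epsilon}\def\ze{\zeta}\def\ff{\infty}

\begin{document}

\title{A necessary and sufficient condition for the range of a L\'evy process with local times to contain an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a real L\'evy process that has local times, and let $u$ be its 1--potential density. Set $h(x)=1-u(x)/u(0)$, and let $K$ and $M$ be the increasing rearrangements of
\[ h(x)\vee h(-x)\qquad\text{and}\qquad h(x)\wedge h(-x). \]
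The range of $X$ over a finite time interval has positive measure, but Kesten showed in 1976 that it can be nowhere dense. We give a necessary and sufficient condition, in terms of $K$ and $M$ alone, for it to contain an interval. Neither symmetry nor any regularity of the L\'evy measure is assumed.

When $K$ and $M$ are comparable the condition reduces to the Barlow--Hawkes condition for the continuity of local times. In general it is weaker, and it is not determined by the symmetric part of $u$. For example, a process with Cauchy negative jumps, and summable positive jumps with L\'evy measure $\nu$, covers an interval if and only if $\nu(x,\ff)$ is bounded by a power of $\log 1/x$ near 0.
\end{abstract}

\section{Introduction}

Let $X=\{X_t,t\ge0\}$ be a real L\'evy process, not compound Poisson, for which 0 is regular for $\{0\}$. Then $X$ has local times and a continuous 1--potential density $u$; see \cite[Chapters II and V]{Be}. Let $T_x=\inf\{t\ge 0:X_t=x\}$, and let $\ze$ be an independent exponential time with mean 1. The function
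\begin{equation}
h(x):=P^0(T_x>\ze)=1-\frac{u(x)}{u(0)}
\end{equation}
is continuous and subadditive. It satisfies $0<h(x)<1$ for $x\ne0$, and tends to 1 as $|x|\to\ff$.

The range $R_t=\{X_s:0\le s\le t\}$ has positive Lebesgue measure. Kesten \cite{Ke} discovered that it may nevertheless contain no interval. Pruitt and Taylor \cite{PT} showed that this happens for asymmetric Cauchy processes with jumps of both signs, and Barlow \cite{B81} proved a zero--one law for the property. On the other hand, $R_t$ does contain an interval if $X$ has jumps of only one sign, or if its local times are jointly continuous. Barlow and Hawkes \cite{BH,B88} determined exactly when the local times are jointly continuous. We are not aware of a corresponding criterion for the range, and the purpose of this paper is to give one.

Our starting point is the work of Marcus and Rosen \cite{MR} on local times of Markov processes that are not symmetric, which is continued in \cite{FMR,FR}. For symmetric processes, isomorphism theorems turn questions about local times, including covering questions, into questions about Gaussian processes \cite{MR92,DLP}. Without symmetry lower bounds are the main difficulty, and \cite{MR} obtains them by comparison with a symmetric kernel. In these papers, as in \cite{BH,B88,EK}, the answers involve only the symmetric part of the potential density. For the range this is no longer so.

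Set
\[ \ka(x)=h(x)\vee h(-x),\qquad m(x)=h(x)\wedge h(-x). \]
Writing $|\cdot|$ for Lebesgue measure, define for $0<y\le1$,
\begin{equation}
K(y)=\inf\{r:|\{\ka\le r\}|\ge y\},\qquad M(y)=\inf\{r:|\{m\le r\}|\ge y\},
\end{equation}
\begin{equation}
s(y)=\log\frac1y,\qquad g(y)=\log\frac{2K(y)}{M(y)}.
\end{equation}
Let $x_0=1$ and $x_i=|\{\ka\le 2^{-i}K(1)\}|$, $i\ge1$. The Barlow--Hawkes theorem says that $X$ has jointly continuous local times if and only if
\begin{equation}\label{BH}
\sum_{i\ge1}\big(2^{-i}s(x_i)\big)^{1/2}<\ff.
\end{equation}

A {\it scheme} consists of numbers $\ga_i\in[1,2]$, $i\ge1$, finitely many {\it removal points} $1\ge y_1\ge y_2\ge\cdots>0$, and weights $d_j\ge0$. Put
\begin{equation}\label{scheme}
\Pi(y)=\prod_{i\ge 1:\,x_i\ge y}\ga_i,\quad
N(y)=\Pi(y)\sum_{j:\,y_j\le y}\frac{d_j}{\Pi(y_j)},\quad
\EE(y)=\sum_{i\ge 1:\,x_i\ge y}(2-\ga_i)^2N(x_i).
\end{equation}
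As $y$ decreases from 1, the function $N$ is multiplied by $\ga_i$ at $x_i$, is reduced by $d_j$ just after $y_j$, and ends at 0. We call $N(1)=\sum_jd_j/\Pi(y_j)$ the {\it size} of the scheme. The scheme is {\it admissible} if all $d_j\le1$ and
\begin{equation}\label{adm}
\EE(y)+\sum_{j:\,y_j\ge y}g(y_j)\le s(y),\qquad 0<y\le1.
\end{equation}
Let $\Ga=\Ga(K,M)$ be the supremum of the sizes of admissible schemes.

\begin{theorem}\label{main}
{\rm I.} If $\Ga<\ff$ then, almost surely, $R_t$ contains an interval for every $t>0$.

{\rm II.} If $\Ga=\ff$ then, almost surely, $R_t$ is nowhere dense for every $t>0$.
\end{theorem}

To interpret (\ref{adm}), think of $N(y)$ as the number of passages of $X$ through a $\ka$--ball of measure $y$. Typically it doubles each time $K$ is halved, and $\EE$ is the large deviation cost of slower growth. It decreases only when a passage misses the ball altogether, and this costs $g(y)$. There are about $e^{s(y)}$ balls to choose from. Thus $\Ga=\ff$ means that any number of passages can be eliminated somewhere.

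In many cases the variational problem can be solved.

\begin{theorem}\label{cases}
{\rm I.} $R_t$ contains an interval if
\begin{equation}\label{thin}
\limsup_{y\to0}\,K^p(y)\,\frac{M(y)}y<\ff\qquad\text{for some }p>0.
\end{equation}

{\rm II.} Suppose $K/M$ is bounded. Then $R_t$ contains an interval if and only if (\ref{BH}) holds.

{\rm III.} Suppose $K(y)/K(y^2)$ is bounded. Then $R_t$ contains an interval if and only if at least one of (\ref{BH}) and (\ref{thin}) holds.
\end{theorem}

The next theorem locates the transition between the one--sided Cauchy process and the processes in \cite{PT}.

\begin{theorem}\label{cauchy}
Let $X=Y+W$, where $Y$ is a Cauchy process with no positive jumps and $W$ is an independent subordinator with L\'evy measure $\nu$. Then $\ka(x)\asymp(\log1/|x|)^{-1}$ near 0, so (\ref{BH}) fails. The range $R_t$ contains an interval if and only if, for some $p>0$,
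\[ \nu(x,\ff)=O\big((\log1/x)^p\big)\qquad\text{as }x\downarrow0. \]
\end{theorem}

In particular, a process with discontinuous local times and infinitely many small jumps of each sign can cover an interval.

\begin{remark}{\rm When points are polar the range has measure zero. Processes of bounded variation with a non--zero drift hit points, but 0 is not regular for $\{0\}$, and we do not treat them.}\end{remark}

In Section \ref{sec2} we reduce the problem to the cover times of a rebirthed process, in the sense of \cite[Section 7]{MR}, and show how to compare these with the cover times of explicit non--reversible chains on ordered trees. The comparison rests on the method of Matthews \cite{Ma}. The use of branching processes to study cover times of trees goes back to Aldous \cite{Al}. In Section \ref{sec3} we embed a suitable tree in the line, and in Section \ref{sec4} we arrange an arbitrary finite set as a tree. Theorems \ref{cases} and \ref{cauchy} are proved in Section \ref{sec5}. Constants $c,C>0$ may change from line to line, and depend only on $X$ unless a subscript indicates otherwise.

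\section{Comparing the L\'evy process to chains on trees}\label{sec2}

Let $\widetilde X$ be $X$ killed at rate 1 and reborn at 0 each time it dies. Its mean hitting times satisfy $\widetilde H(x,y)=h(y-x)(1+\widetilde H(0,y))$. Hence
\begin{equation}\label{Hh}
\widetilde H(x,y)=\frac{h(y-x)}{1-h(y)}\asymp h(y-x),\qquad x,y\in[-1,1].
\end{equation}
For a finite set $V\subset[-1,1]$ with a marked point $o$, let $\CC(V)$ be the mean time that $\widetilde X$, started at $o$, needs to visit all of $V$ and then return to $o$. Changing $o$ changes $\CC(V)$ by at most a constant.

\begin{lemma}\label{reduce}
If $\sup_V\CC(V)<\ff$, the conclusion of Theorem \ref{main}, {\rm I} holds. Otherwise the conclusion of Theorem \ref{main}, {\rm II} holds.
\end{lemma}

\Proof The time $T$ of the first jump of modulus greater than $\ep$ is independent of the process with these jumps removed, for which 0 is also regular for $\{0\}$. Reversing that process at $T$ shows that $X_{T-}$ is visited before $T$. By the Markov property the same is true at every jump. So $R_t$ is closed.

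We recall the zero--one law; cf.\ \cite{B81}. By independence of the increments, $P(R_t\text{ is nowhere dense})=e^{-\lambda t}$ for some $\lambda\in[0,\ff]$. Suppose $\lambda<\ff$. The mean number of intervals $[j/n,(j+1)/n]\subset[0,1]$ whose image has interior is at most $\lambda$. By Fatou's lemma, all but finitely many times in $[0,1]$ have a neighborhood with nowhere dense image. By Baire's theorem $R_1$ has no interior, so $\lambda=0$.

If $\sup_V\CC(V)<\ff$, then $\widetilde X$ visits all the rationals in $[-1,1]$ in finite time, hence in finitely many lives. The range of one of these lives is somewhere dense, so $\lambda=\ff$. Conversely, if $\lambda=\ff$, then $R_1$ contains some fixed interval $I$ with positive probability. Since $h<1$, each translate of $I$ is covered in a single life with positive probability. Finitely many translates cover $[-1,1]$, so $\sup_V\CC(V)<\ff$.\qed

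Observing $\widetilde X$ on $V$, and replacing the waiting times by exponential times with the same means, gives a Markov chain with the same $\widetilde H$ and $\CC(V)$. For any irreducible chain $Y$ on $V$ we write $\CC(Y)$ for the mean time to cover $V$ from $o$ and return.

\begin{lemma}\label{compare}
Let $Y,Y'$ be irreducible continuous time chains on $V$ with mean hitting times $H,H'$. If, for some function $\theta$,
\[ H(x,y)\le H'(x,y)+\theta(y)-\theta(x),\qquad x\ne y, \]
then $\CC(Y)\le\CC(Y')$.
\end{lemma}

\Proof Let $\sigma,\tau$ be total orders on $V-\{o\}$. Let $z_1,\ldots,z_k$ be the points that no other point follows in both orders. List them so that they increase in $\sigma$, and therefore decrease in $\tau$. Set
\[ \ell_H(\sigma,\tau)=H(o,z_1)+H(z_1,z_2)+\cdots+H(z_k,o). \]
Fix $\tau$, list the points as $v_1,v_2,\ldots$ in decreasing $\tau$--order, and let $\sigma$ be the order of the first visits of $Y$. Let $U_i$ be the time needed to visit $v_1,\ldots,v_i$. Given the past at $U_{i-1}$, the mean of $U_i-U_{i-1}$ is $H(Y_{U_{i-1}},v_i)$ if $v_i$ is still unvisited, and is 0 otherwise. The unvisited $v_i$ are exactly $z_1,\ldots,z_k$. Thus $E\ell_H(\sigma,\tau)=\CC(Y)$ for every fixed $\tau$.

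Let $Y^*$ be the time reversal of $Y$. With $\pi$ the stationary law and $\Psi(x,y)=\int_0^\ff(p_t(x,y)/\pi(y)-1)\,dt$, we have \cite[Chapter 2]{AF}
\begin{equation}\label{fund}
H(x,y)=\Psi(y,y)-\Psi(x,y),\qquad H^*(y,x)=\Psi(x,x)-\Psi(x,y).
\end{equation}
So the $H$--length of a cycle equals the $H^*$--length of its reverse. Let $\tau$ now be the order of the first visits of $Y^*$. The preceding argument gives $E\ell_H(\sigma,\tau)=\CC(Y^*)$ for every fixed $\sigma$. Taking for $\sigma$ the order of the first visits of an independent copy of $Y'$, we get
\[ \CC(Y^*)=E\ell_H(\sigma,\tau)\le E\ell_{H'}(\sigma,\tau)=\CC(Y'). \]
When $Y'=Y$ this is an equality, so $\CC(Y^*)=\CC(Y)$.\qed

We now define the chains used for comparison. Consider a finite ordered rooted tree whose set of leaves $V$ lies at depth $J$, and write $\prec$ for the order of the leaves. To level $j\in[1,J]$ attach $q_j\in[0,1)$ and $a_j\ge1$. Set
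\begin{equation}
k_0=1,\qquad k_j=\frac{k_{j-1}}{a_j(1-q_j)},\qquad F_j=\sum_{l=j}^Jk_{l-1}\frac{q_l}{1-q_l}.
\end{equation}
A {\it pass} through a leaf is a stay there of exponential length with mean $k_J/\#V$. A pass through a vertex of depth $j-1$ treats its children in order. It skips each child with probability $q_j$, and otherwise makes a geometric number of passes through it, with values in $\{1,2,\ldots\}$ and mean $a_j$. All these choices are independent. By lack of memory, repeated passes through the root define a Markov chain $Y'$ on $V$.

Given $n$ passes through the root, let $Z(v)$ be the number of passes through $v$. This is a tree--indexed branching process. Let $p(n)$ be the probability that $Z$ vanishes at some leaf.

\begin{lemma}\label{tree}
Suppose the ancestors of the leaves $x,y$ first differ at level $j$. Then, for a function $\theta$ on $V$,
\begin{equation}\label{Htree}
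H'(x,y)+\theta(y)-\theta(x)=\begin{cases}F_j,&x\prec y,\\F_j+k_{j-1},&y\prec x.\end{cases}
\end{equation}
A pass through a vertex of depth $j-1$ misses a given leaf below it with probability $F_j/(F_j+k_{j-1})$. Moreover, for all $n\ge 1$,
\begin{equation}\label{pn}
np(n)-4(1+F_1)\le\CC(Y')\le\frac n{1-p(n)}+4(1+F_1).
\end{equation}
\end{lemma}

\Proof Call $\#V$ times the time spent at $y$ the local time at $y$. A pass through the ancestor of $y$ at depth $l$ produces mean local time $k_l$. Starting from $y$, the mean local time until the current pass through its ancestor at depth $j-1$ ends is
\[ k_J+\sum_{l=j}^J(a_l-1)k_l=F_j+k_{j-1}. \]
Hence such a pass hits $y$ with probability $k_{j-1}/(F_j+k_{j-1})$. Starting from $x$, the corresponding mean is $k_{j-1}$ if $x\prec y$, and 0 otherwise.

Let $G(x,y)$ be the mean local time at $y$, and $\theta(x)$ the mean time, that remain in the current pass through the root, starting from $x$. A full pass has mean duration 1, and the stationary law is uniform. So (\ref{fund}) gives $H'(x,y)=G(y,y)-G(x,y)-\theta(y)+\theta(x)$, which is (\ref{Htree}). It also gives $\theta\le 1+F_1$ and $H'\le2(1+F_1)$. By Wald's identity, $\CC(Y')$ is therefore within $4(1+F_1)$ of the mean number of passes needed to cover $V$. This mean is $\sum_{l\ge0}p(l)$, and $p$ is non--increasing and submultiplicative.\qed

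We use two kinds of levels. At a {\it birth level} $q_j=0$, so $k_j=k_{j-1}/a_j$. At a {\it death level} $a_j=1/(1-q_j)$, so the mean offspring is 1 and $k_j=k_{j-1}$.

\subsection{Properties of $h$ and of schemes}

The next lemma substitutes for regularity assumptions on $h$. It shows that $m$ is a metric, and that the balls of $m$ and $\ka$ are nested up to constants.

\begin{lemma}\label{geom}
\begin{itemize}
\item[(i)] $m$ is subadditive.
\item[(ii)] If $h(b)\le h(-a)/2$, then $h(a+b)\ge h(a)/2$.
\item[(iii)] If $\ka(b)\le\ka(a)/2$ or $m(b)\le m(a)/2$, then $h(a+b)\ge h(a)/2$.
\item[(iv)] For all $a,b$, either $m(b)\le3m(a)$ or $\ka(a)\le3\ka(b)$.
\item[(v)] If $\ka(b)<K(y)/3$, then $m(b)\le3M(y)$. The set $B(y)=\{\ka\le3K(y),\,m\le3M(y)\}$ has measure at least $y$.
\item[(vi)] A finite set of $m$--diameter at most $D$ can be ordered so that $x\prec y$ implies $h(y-x)\le2D$.
\end{itemize}
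\end{lemma}

\Proof For $a\ne b$, the Markov property at $T_b\wedge\ze$ gives
\begin{equation}\label{first}
P^0(T_a<T_b\wedge\ze)\ge1-\frac{h(a)}{h(a-b)}.
\end{equation}
Adding this to the same inequality with $a$ and $b$ interchanged gives $m(a-b)\le h(a)+h(b)$. Also $m(a+b)\le h(a)+h(b)$. Since $m$ is even, (i) follows. By (\ref{first}) again,
\[ h(a+b)\ge P^0(T_b<T_{a+b}\wedge\ze)\,h(a)\ge\Big(1-\frac{h(b)}{h(-a)}\Big)h(a), \]
which gives (ii). Under the hypothesis of (iii), either $h(b)\le h(-a)/2$ and we use (ii), or $h(-b)\le h(a)/2$ and we use subadditivity.

For (iv), suppose $m(b)>3m(a)$. Then $m(a)\le m(a+b)/2$, so (iii) gives $h(\pm b)\ge h(\pm(a+b))/2$. Hence $\ka(a)\le\ka(a+b)+\ka(b)\le3\ka(b)$.

If $m(b)>3M(y)$, then by (iv), $\{m\le M(y)\}\subset\{\ka\le3\ka(b)\}$, so $3\ka(b)\ge K(y)$. If there is such a $b$ with $\ka(b)\le K(y)$, then $B(y)\supset\{m\le M(y)\}$. If not, $B(y)\supset\{\ka\le K(y)\}$. This proves (v).

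For (vi), orient each pair $x\to y$ so that $h(y-x)\le D$. In a tournament, a vertex of maximal out--degree reaches every other vertex in at most two steps. Put such a vertex first, remove it, and repeat.\qed

By (i) there is a $c_0>0$ with
\begin{equation}\label{lin}
m(x)\ge c_0(|x|\wedge1).
\end{equation}
Since $|A+A'|\ge|A|+|A'|$, the functions $K$ and $M$ are subadditive. They are therefore continuous, and $M(y)/y\le2M(y')/y'$ for $y'\le y$, and likewise for $K$. Set
\[ w(y)=s(y)-g(y)=\log\frac{M(y)}{2yK(y)},\qquad i(y)=\#\{i\ge1:x_i\ge y\}. \]
Then $K(y)\asymp2^{-i(y)}$, and for $y'\le y$,
\begin{equation}\label{w1}
w(y')\ge w(y)+\log\frac{K(y)}{K(y')}-\log2,\qquad i(y)\log 2\le w(y)+C.
\end{equation}
Furthermore $g(y')\ge g(y)-(s(y')-s(y))-\log2$, so
\begin{equation}\label{w2}
w(y')\le2\big(s(y')-g(y)\big)+1\qquad\text{if }y'\le y\text{ and }w(y)\ge0.
\end{equation}

Both halves of the proof lose constants in exponents. The next lemma shows that this does no harm. For $A>0$, call a scheme {\it $A$--sparse} if, for all $j$,
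\begin{itemize}
\item[(S1)] $d_j\le As(y_j)/g(y_j)$;
\item[(S2)] $w(y_1)\ge2$, $\ w(y_{j+1})\ge2w(y_j)$, and $s(y_j)\le Aw(y_{j+1})$;
\item[(S3)] $\EE(y)\le As(y)$ for all $y$, and $\EE(y)\le A(s(y)-g(y_j))$ for $y\le y_j$.
\end{itemize}

\begin{lemma}\label{sparse}
The following are equivalent: {\rm (a)} $\Ga=\ff$; {\rm (b)} for some $A$, there are $A$--sparse schemes of arbitrarily large size; {\rm (c)} this holds for every $A>0$. Moreover, an $A$--sparse scheme with $A\le1/5$ satisfies
\begin{equation}\label{round}
(\lceil d_j\rceil-1)g(y_j)\le2Aw(y_j),\qquad\sum_{l\le j}\lceil d_l\rceil g(y_l)\le g(y_j)+4Aw(y_j).
\end{equation}
\end{lemma}

\Proof We first prove (\ref{round}). If $d_j>1$, then (S1) gives $g(y_j)<As(y_j)$, so $d_jg(y_j)\le As(y_j)\le2Aw(y_j)$. This is the first inequality. It implies $\lceil d_l\rceil g(y_l)\le s(y_l)$, and $\sum_{l<j}s(y_l)\le2Aw(y_j)$ by (S2).

(c)$\Rightarrow$(a). Take $A=1/5$ and split each $d_j$ into $\lceil d_j\rceil$ weights of size at most 1. Since $w(y_j)\le s(y)-g(y_j)$ for $y\le y_j$, (\ref{round}) and (S3) give (\ref{adm}).

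(b)$\Rightarrow$(c). For fixed $\ga_i$, both $N$ and $\EE$ are increasing linear functions of the weights. Keep only the indices $j$ in the residue class mod $L$ that contributes most to the size. This replaces $A$ in (S2) by $2^{1-L}A$. Then multiply all the weights by a small constant.

(a)$\Rightarrow$(b). In an admissible scheme $\sum_{l<j}g(y_l)\le w(y_j)$. So at most three removal points have $w<2$. Discard them, and group the others as $J_n=\{j:2^n\le w(y_j)<2^{n+1}\}$. Keep the best residue class of $n$ mod 3. By (\ref{w1}), the groups that remain occur in the order of $n$.

Let $W=\sum_{j\in J_n}d_j/\Pi(y_j)$, and let $J'$ be the shortest initial part of $J_n$ that contributes at least $W/2$. The sum of $g(y_j)$ over $J'$ without its last element is at most $2^{n+1}$. So either the last element contributes at least $W/4$, or some $j\in J'$ contributes at least $2^{-n-1}g(y_j)W/4$. In both cases some $j\in J'$ has $W\Pi(y_j)\le8s(y_j)/g(y_j)$. Replace the whole group by this point, with weight $W\Pi(y_j)/2$. Since $j\in J'$, this does not increase $N$ anywhere. The new scheme is 4--sparse, and its size is at least $(N(1)-3)/6$.\qed

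\section{Lower bounds for the cover time}\label{sec3}

\noindent{\bf Proof of Theorem \ref{main}, II\ \ } Assume $\Ga=\ff$. We fix a large integer $L$, and then a small $A$ depending on $L$. We show that every $A$--sparse scheme gives a set $V$ with
\begin{equation}\label{goal}
\CC(V)\ge N(1)/C_L-C_L.
\end{equation}
By Lemmas \ref{sparse} and \ref{reduce} this suffices.

\medskip\noindent{\it Step 1. Windows.} Let $\La=2^{11}$ and $\phi=KM$. Fix a small $t_0$ and choose $t_n$ with $\phi(t_n)=\La^{-n}\phi(t_0)$. Call $(t_{n+1},t_n]$ a slot, and $I_b=(t_{(b+1)L},t_{bL}]$ a block. Over a block, $K$ and $M$ vary by a factor of at most $\La^L$. Call $I_b$ {\it active} if $b=0$ or one of the following holds:
\begin{itemize}
\item[($\alpha$)] $I_b$ or $I_{b-1}$ contains a removal point;
\item[($\beta$)] $I_b$ contains an $x_i$ with $i$ a multiple of $L$;
\item[($\ga$)] $K/M\le\La^{4L}$ somewhere in $I_b$.
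\end{itemize}
In the $j$--th active block choose a slot $(u_{j+1},v_j]$ of least logarithmic length. Put $u_1=t_0$ and $v_0=1$. We refer to $[v_j,u_j]$ as window $j$. We stop at an index $J$ for which $v_J$ lies below all the removal points.

By ($\beta$) and ($\alpha$),
\begin{equation}\label{win1}
K(v_{j-1})\le C_LK(v_j),\qquad M(y_l)\le C_LM(v_j)\ \text{ for }y_l\in[v_j,v_{j-1}).
\end{equation}
We also have
\begin{equation}\label{win2}
12M(u_j)<K(v_j)\qquad\text{or}\qquad M(u_j)\le\La^{2L}M(v_j).
\end{equation}
Indeed, the second inequality holds if the window contains no inactive block. Otherwise let $t$ be the top of its first inactive block. Then $M(u_j)\le\La^LM(t)\le\La^{-3L}K(t)\le\La^{-L}K(v_j)$.

Among the first $j$ active blocks, at most $C\log(2+w(v_j)^+)$ are of type ($\alpha$), by (S2) and (\ref{w1}). At most $i(v_j)/L+1$ are of type ($\beta$). If one of them, $I_b$, is of type ($\ga$), then $\La^{-bL}\ge\La^{-6L}K^2(v_j)$, so $b\le Ci(v_j)/L+C$. By (\ref{w1}),
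\begin{equation}\label{jw}
j\le Cw(v_j)/L+C_L.
\end{equation}
Over a block, the increment of $s$ exceeds that of $w$ by at most $L\log\La$. By the choice of the slots, (\ref{w1}) and (\ref{jw}),
\begin{equation}\label{loss}
\sum_{l<j}\log\frac{v_l}{u_{l+1}}\le\frac{w(v_j)}L+Cj\le\frac{Cw(v_j)}L+C_L.
\end{equation}

\noindent{\it Step 2. The set $V$.} Let $D_j$ be a maximal subset of $B(u_j)$ whose non--zero differences satisfy $\ka\ge K(v_j)$ and $m\ge M(v_j)$. The set of excluded differences has measure at most $2v_j$. So $\#D_j\ge u_j/(2v_j)$ by Lemma \ref{geom}, (v), and
\begin{equation}\label{count}
\log\prod_{l\le j}\#D_l\ge s(v_j)-Cw(v_j)/L-C_L.
\end{equation}
Order $D_j$ by Lemma \ref{geom}, (vi), so that $x\prec y$ implies $h(y-x)\le12M(u_j)$. Then $h(x-y)\ge K(v_j)/C_L$. For if $12M(u_j)<K(v_j)$, then $h(x-y)=\ka(x-y)$; and if not, $h(x-y)\ge M(v_j)\ge K(v_j)/C_L$ by (\ref{win2}).

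Let $V=D_1+\cdots+D_J$, ordered lexicographically. By Lemma \ref{geom}, (iv), the product $\chi=\ka m$ satisfies $\chi(b+b')\le8(\chi(b)\vee\chi(b'))$. So, by induction, a sum $b=\sum_{l\ge j}b_l$ with $\chi(b_l)\le36\phi(u_l)$ has $\chi(b)\le288\phi(u_j)$. In particular $V\subset[-1,1]$ if $t_0$ is small.

Suppose $x$ and $y$ first differ in digit $j$. Then $y-x=a+b$, where $a$ is a non--zero difference of elements of $D_j$ and $\chi(b)\le288\phi(v_j)/\La\le\chi(a)/4$. By Lemma \ref{geom}, (iii), $h(y-x)\ge h(a)/2$. Thus all the sums are distinct, and
\begin{equation}\label{emb}
h(y-x)\ge M(v_j)/2,\qquad\text{and}\qquad h(y-x)\ge K(v_j)/C_L\ \text{ if }y\prec x.
\end{equation}

Form a tree with two levels for each window $j$. The first is a death level, at which each vertex has $\#D_j$ children. The second is a birth level without branching, with mean $a^{(j)}=2^{i(v_j)-i(v_{j-1})}\le C_L$. Choose the death probabilities so that $F=M(v_j)$ at the death level of window $j$. At that level $k=2^{-i(v_{j-1})}\le C_LK(v_j)$. By (\ref{Hh}), (\ref{emb}) and Lemmas \ref{compare} and \ref{tree}, to get (\ref{goal}) it is enough to show that $p(n_0)\ge1/C_L$ for $n_0=\lfloor N(1)\rfloor$.

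\medskip\noindent{\it Step 3. Following the scheme along a branch.} Let $\delta_j$ be the sum of $\lceil d_l\rceil$ over $y_l\in[v_j,v_{j-1})$, and let $\rho_j=\Pi(v_j)/\Pi(v_{j-1})\in[1,a^{(j)}]$. Define
\[ n_j'=(n_{j-1}-\delta_j)^+,\qquad n_j=\lfloor\rho_jn_j'\rfloor. \]
By induction, $n_j\le\Pi(v_j)\sum_{y_l<v_j}d_l/\Pi(y_l)$, and $n_j'\le N(x_i)$ for $x_i\in[v_j,v_{j-1})$. Consequently $n_J=0$, and
\begin{equation}\label{cost}
(a^{(j)}-\rho_j)^2n_j'\le C_L\big(\EE(v_j)-\EE(v_{j-1})\big).
\end{equation}

We estimate the probability that $n'=n_j'\ge1$ individuals have at most $n=n_j$ descendants after the two levels of window $j$. Feige's inequality \cite{Fe} says that a sum of independent non--negative variables with means at most 1 is less than its mean plus 1 with probability at least $1/13$. So with at least this probability there are at most $n'$ individuals after the death level.

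If $a=a^{(j)}\ge2$, then $n'$ individuals have at most $n$ offspring at the birth level with probability $P({\rm Bin}(n,1/a)\ge n')$. The same event has probability at least $1/2$ for ${\rm Bin}(n,n'/n)$. By the entropy inequality, our probability is at least $\frac14e^{-2I}$, where $I$ is the relative entropy of the second law with respect to the first. Moreover,
\[ I\le\frac{(an'-n)^2}{n(a-1)}\le2(a-\rho_j)^2n'+2. \]
By (\ref{cost}), the probability we are estimating is at least
\begin{equation}\label{open}
c\exp\big(-C_L(\EE(v_j)-\EE(v_{j-1}))\big),
\end{equation}
where $c$ does not depend on $L$.

After window $j-1$ we track exactly $n_{j-1}$ individuals, adding fictitious ones if necessary. This only increases $Z$. Call a vertex of window $j$ {\it open} if the first $n_j'$ of them have at most $n_j$ descendants there. The other $n_{j-1}-n_j'\le\delta_j$ individuals are no longer tracked. By Lemma \ref{tree} and (\ref{win1}), their families are all absent from a given leaf with probability at least
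\begin{equation}\label{absent}
\prod_{y_l\in[v_j,v_{j-1})}\exp\big(-\lceil d_l\rceil(g(y_l)+C_L)\big).
\end{equation}
For a leaf $x$, let $\Omega_x$ be the event that all its ancestors are open and all the untracked families along its branch are absent from $x$. Then $Z(x)=0$ on $\Omega_x$. The events involved depend on disjoint sets of offspring variables. So $P(\Omega_x)=p_1\cdots p_J$, where $p_j$ is at least the product of (\ref{open}) and (\ref{absent}). If $x$ and $x'$ share exactly $j$ initial digits, then $P(\Omega_x\cap\Omega_{x'})\le P(\Omega_x)\prod_{l>j}p_l$. The second moment method, as in \cite{Ly}, gives
\begin{equation}\label{second}
\frac1{p(n_0)}\le\sum_{j=0}^J\Big(\prod_{l\le j}p_l\,\#D_l\Big)^{-1}.
\end{equation}

Let $\sigma=s(v_j)-g(y_*)$, where $y_*$ is the last removal point in $[v_j,1]$. If there is none let $\sigma=s(v_j)$. By (\ref{w2}), $w(v_j)\le2\sigma+1$. By (S2), (S3) and (\ref{round}),
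\[ \EE(v_j)\le A\sigma,\qquad s(v_j)-\sum_{y_l\ge v_j}\lceil d_l\rceil g(y_l)\ge(1-4A)\sigma,\qquad\sum_{y_l\ge v_j}\lceil d_l\rceil\le\log_2(1+\sigma)+6A\sigma. \]
Together with (\ref{jw}) and (\ref{count}), these give
\[ \log\prod_{l\le j}p_l\,\#D_l\ge\Big(1-\frac CL-C_LA\Big)\sigma-C_L\log(2+\sigma)\ge\frac\sigma2-C_L\ge j-C_L, \]
when $L$ is large and $A$ is small. So the right--hand side of (\ref{second}) is at most $C_L$.\qed

\section{Upper bounds for the cover time}\label{sec4}

In this section $\Ga<\ff$, and $V\subset[-1,1]$ is finite. Let $z_n$ be the largest $y$ with $w(y)=2^n$, and set $\mu_n=M(z_n)$ and $r_n=K(z_n)$. We take $n\ge n_*$, where $n_*\ge 3$ is large and depends only on $X$. We write $Q_n$ for any quantity bounded by $\exp(C2^n)$. By (\ref{w1}), and because $w\le2^{n+1}$ on $[z_{n+1},1]$,
\begin{equation}\label{vol}
1/r_{n+1}\le Q_n,\qquad|\{m\le\ell\}|\ge\ell/Q_n\ \text{ for }\mu_{n+1}\le\ell\le\mu_n.
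\end{equation}
The scheme with $\ga_i\equiv2$ and $\lfloor s(z_n)/g(z_n)\rfloor$ unit weights at $z_n$ is admissible. Since $g\le2K/M$, its size is at least $c2^n\mu_n$. Hence
\begin{equation}\label{summ}
\sum_n\mu_n<\ff.
\end{equation}

\subsection{Arranging a finite set as a tree}

\begin{lemma}\label{order}
There are a total order on $V$, a function $\theta$ with $|\theta|\le1$, and nested partitions $\PP_n$ of $V$ into order intervals, with the following properties. We have $\#\PP_n\le Q_n/\mu_n$. Each cell of $\PP_n$ has $m$--diameter at most $12\mu_n$. If $x\prec y$ lie in the same cell of $\PP_n$, then
\begin{equation}\label{fwd}
h(y-x)\le C\mu_{n+1}+\theta(y)-\theta(x),\qquad|\theta(y)-\theta(x)|\le r_{n+1}.
\end{equation}
\end{lemma}

\Proof We construct ordered partitions $\QQ_{n_*},\PP_{n_*},\QQ_{n_*+1},\ldots$, each refining the one before. The cells of $\QQ_n$ have $m$--diameter at most $12\mu_n$. For $\QQ_{n_*}$ we cut $[-1,1]$ into boundedly many short intervals.

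\medskip\noindent{\it From $\QQ_n$ to $\PP_n$.} Let $D=12\mu_n$ and $\ell=2\mu_{n+1}\vee r_{n+1}\mu_ne^{-2^{n+2}}$. Order a cell provisionally by Lemma \ref{geom}, (vi). We remove pieces from it one at a time. Let $x$ be the first remaining point.

Suppose that $m(a)\le\ell$ implies $\ka(a)\le12D$. Then the next piece consists of all the remaining $y$ with $m(y-x)\le\ell$.

Otherwise, by Lemma \ref{geom}, (iv), $\ka(b)\le4D$ implies $m(b)\le3\ell$. Then the next piece is the order interval from $x$ to the last $x'$ with $m(x'-x)\le\ell$. Every $y$ in it has $m(y-x)\le3\ell$. This is clear if $\ka(y-x)\le4D$. If not, $h(x-y)>4D\ge2h(x'-y)$, so Lemma \ref{geom}, (ii) gives $h(y-x)\le2h(x'-x)$. Also $h(x-x')>2D$, so $h(x'-x)=m(x'-x)\le\ell$.

In both cases the pieces have $m$--diameter at most $6\ell$, and $h(y'-y)\le26D$ whenever $y$ lies in an earlier piece than $y'$. Their first points are more than $\ell$ apart in $m$. So by (\ref{lin}) and (\ref{vol}) there are at most $Q_n\mu_n/\ell\le Q_n$ pieces. These are the cells of $\PP_n$, and we discard the provisional order inside each of them.

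\medskip\noindent{\it From $\PP_n$ to $\QQ_{n+1}$.} If $\ell=2\mu_{n+1}$, let $\QQ_{n+1}=\PP_n$ and $\theta_n=0$. Otherwise write $\mu=\mu_{n+1}$, $r=r_{n+1}$ and $\ell'=6\ell\ge12\mu$. Choose $a$ with $h(a)\le\mu$ and $|a|\ge z_{n+1}/2$. Let $J=\lceil5\ell'/(c_0|a|)\rceil$. By (\ref{lin}), $m(Ja)>4\ell'$ and $J\le C\ell'/z_{n+1}$. Since $\mu/z_{n+1}\le2e^{2^{n+1}}$, for $n_*$ large,
\begin{equation}\label{short}
\ell'+J\mu\le2^{-n}r\mu_n\le r/8,\qquad J\le Q_n\mu_n/\mu_{n+1}.
\end{equation}
Fix a point $\bar x$ in each cell. For $x$ in the cell let $b=x-\bar x$. We claim that there is a $j\in[-J,J)$ with
\begin{equation}\label{between}
h(b-ja)\le3\mu\qquad\text{and}\qquad h((j+1)a-b)\le3\mu.
\end{equation}
Call a number $e$ {\it forward} if $h(e)=m(e)$. We have $m(Ja\pm b)>3\ell'>3\mu$. So $\ka(Ja\pm b)\ge r/3$ by Lemma \ref{geom}, (v), while $h(Ja\pm b)\le2h(Ja)\le r/4$ by Lemma \ref{geom}, (iii). Thus $Ja+b$ and $Ja-b$ are forward.

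Let $j$ be the largest integer in $[-J,J)$ for which $e=b-ja$ is forward. Then $a-e$ is forward too, and $h(e),h(a-e)\le r/8$ by (\ref{short}). If $\ka(e)<r/3$, then $h(e)\le3\mu$ by Lemma \ref{geom}, (v). If not, $h(a-e)\le h(-e)/2$, and Lemma \ref{geom}, (ii) gives $h(e)\le2h(a)\le2\mu$. The same argument applies to $a-e$. This proves (\ref{between}).

To get $\QQ_{n+1}$, split the cell according to $j$, order the parts by increasing $j$, and set $\theta_n(x)=j\mu$. The parts have $m$--diameter at most $6\mu$. If $x$ lies in an earlier part than $y$, then (\ref{between}) gives
\begin{equation}\label{path}
h(y-x)\le6\mu_{n+1}+\theta_n(y)-\theta_n(x).
\end{equation}

In all cases $\mu_{n+1}\#\QQ_{n+1}\le Q_n\,\mu_n\#\QQ_n$. The exponents form a geometric series, so $\#\PP_n\le Q_n/\mu_n$. The cells eventually are single points, which defines the order. Let $\theta=\sum_n\theta_n$. The function $\theta_n$ is constant on the cells of $\QQ_{n+1}$, and $|\theta_n|\le2^{-n}r_{n+1}\mu_n$. This gives the bounds on $\theta$.

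For the first inequality in (\ref{fwd}) we may assume that $\PP_{n+1}$ separates $x$ and $y$. If $\QQ_{n+1}$ separates them we use (\ref{path}). Otherwise $h(y-x)\le C\mu_{n+1}$ by the first construction. The terms $\theta_l$, $l>n$, contribute at most $\mu_{n+1}$.\qed

We make further cuts to control $\ka$. For $x_i\in[z_{n+1},z_n)$, cut each cell of $\PP_n$ successively into order intervals $[x,x']$, where $x$ is the first remaining point and $x'$ is the last point with $\ka(x'-x)\le6K(x_i)$. By (\ref{fwd}), $h(y'-y)\le CK(x_i)$ for all $y\prec y'$ in the cell. For $y\in[x,x']$ we also have $h(x-y)\le h(x'-y)+h(x-x')$. So these intervals have $\ka$--diameter at most $C2^{-i}$. The translates of $B(x_i)$ by their first points are disjoint, and by (\ref{lin}) they lie in a real interval of length $C\mu_n$. So there are at most $C\mu_n/x_i$ intervals in each cell, and at most $Q_n/x_i$ altogether.

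Now form a tree with a birth level of mean 2 at each $x_i$, and a death level with $q=e^{-g(z_n)}\le1/2$ at each $z_n$, $n\ge n_*$. The levels are taken in decreasing order of these points, with the birth level first in case of a tie. We stop at a $z_n$ for which $\PP_n$ consists of single points. The vertices at a level are the order intervals formed by all the cuts made so far. The cuts of $\PP_n$ are made at $z_n$, and no cuts are made before $z_{n_*}$. With $\bar w=1+w^+$, we have
\begin{equation}\label{verts}
\#\{\text{vertices at level }y\}\le\exp\big(s(y)+C\bar w(y)\big).
\end{equation}

Suppose $x\prec y$ are first separated at a level in $[z_{n+1},z_n)$, and let $k$ be the parameter of the preceding level. Then $x,y$ lie in one cell of $\PP_n$, and
\[ F\ge c\mu_{n+1},\qquad\ka(y-x)+|\theta(y)-\theta(x)|\le Ck. \]
If they are separated at $z_{n_*}$, then $F\ge c$. So (\ref{Hh}), (\ref{Htree}), (\ref{fwd}) and Lemma \ref{compare} give $\CC(V)\le C\,\CC(Y')$. By (\ref{summ}), $F_1\le C$. In view of (\ref{pn}) and Lemma \ref{reduce}, it remains to find an $N_0$, independent of $V$, with $p(N_0)\le1/2$.

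\subsection{Proof of Theorem \ref{main}, I}

We show that, with probability at least $1/2$, any branch on which $Z$ vanishes produces a sparse scheme of size $N_0$.

Fix a branch. At a level with mean offspring $a\in\{1,2\}$, let $Z$ and $Z'$ be the populations before and after the level, and put $\De=(\sqrt{aZ}-\sqrt{Z'})^+$.

At a birth level the offspring variables are non--negative with second moment 6. So $P(2Z-Z'\ge t\,|\,Z)\le e^{-t^2/(12Z)}$, which implies $P(\De^2\ge v\,|\,Z)\le e^{-v/6}$. Therefore
\begin{equation}\label{mgf}
E\big(e^{\De^2/12}\,|\,Z\big)\le2.
\end{equation}
Let $S(y)$ be the sum of $\De^2$ over the birth levels $x_i\ge y$.

At the death level $z_n$ write $s=s(z_n)$ and $g=g(z_n)$, so that $s=2^n+g$. The offspring variable $\xi$ has mean 1 and variance at most $4e^{-g}$. So $Ee^{\lambda(1-\xi)}\le\exp(2e^{-g/2}\lambda^2)$ for $0\le\lambda\le g/2$, and
\[ P\big(Z-Z'>3e^{-g/4}\sqrt{Zv}+6v/g\,\big|\,Z\big)\le e^{-v}. \]
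Take $v=Cs$ and sum over the vertices, using (\ref{verts}). With probability at least $3/4$, at every vertex of every death level,
\begin{equation}\label{death}
Z-Z'\le C\big(e^{-g/4}\sqrt{Zs}+s/g\big),\qquad\text{and hence}\qquad\De\le C2^{n/2}.
\end{equation}

Let $B$ be a large constant. Say that $z_n$ is a {\it removal} on the branch if $Z'<Z\le B2^n$. Given the past, this has probability at most $B2^ne^{-g(z_n)}$. We claim that for $A=A(B)$ large, with probability at least $3/4$, the following hold on all branches and at all levels $y$:
\begin{itemize}
\item[(G1)] $S(y)\le As(y)$;
\item[(G2)] $S(y)\le A(s(y)-g(z_n))$ if $z_n\ge y$ is a removal;
\item[(G3)] $s(z_n)\le A2^{n'}$ if $z_n$ and $z_{n'}$ are removals and $n<n'$.
\end{itemize}
To see this we use (\ref{verts}), (\ref{mgf}) and $i(y)\le C\bar w(y)$. The mean number of vertices at level $y$ that violate (G1) is at most $\exp((C-A/12)s(y))$, and $\bar w(y)\le Cs(y)$. For (G2), with given $n$, it is at most $B\exp((C-A/12)\sigma)$, where $\sigma=s(y)-g(z_n)\ge2^n$, and $\bar w(y)\le C\sigma$ by (\ref{w2}). For (G3), with given $n,n'$, it is at most $B^2\exp(C2^{n'}-g(z_n))$, and a violation requires $g(z_n)>(A-1)2^{n'}$. Since $e^{-\bar w(y)}$ is summable over the levels, by (\ref{w1}), the total is at most $1/4$ for large $A$. None of these constants depends on $N_0$ or $V$.

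Assume (\ref{death}) and (G1)--(G3), and suppose that $Z$ vanishes on some branch. Starting from $N=N_0$, we define a number $N$ along this branch, until $Z$ first vanishes. Write $N'$ for its value after a level.
\begin{itemize}
\item At $x_i$, $N'=\ga_iN$, where $\ga_i\in[1,2]$ makes $N'$ as close to $Z'$ as possible.
\item At a removal, $N'=NZ'/Z$. This is a removal point with weight $N-N'$.
\item At every other death level, $N'=N$.
\end{itemize}
For large $B$, (\ref{death}) shows that $Z$ can vanish only at a removal. So $N$ ends at 0, and we have a scheme of size $N_0$.

Let $\beta=(\sqrt N-\sqrt Z)^+$. It can increase only at a death level $z_n$ that is not a removal, and then by at most $C2^{n/2}$. So $\beta\le C2^{n/2}$ from $z_n$ until the next death level. The ratio $(N/Z)\vee1$ can increase only at a death level with $Z>B2^n$, after which $\sqrt{Z'}\ge(\sqrt B-C)2^{n/2}$. So for large $B$ we always have $N\le3Z/2$.

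By (\ref{death}), the weight at a removal $z_n$ is at most $C\sqrt B\,s(z_n)/g(z_n)$. This gives (S1), and (G3) gives (S2). For (S3), consider the cost $(2-\ga_i)^2N'$ of a birth level. It is 0 if $\ga_i=2$. If $\ga_i=1$, then $Z'\le N\le3Z/2$, so the cost is $N\le C\De^2$. If $1<\ga_i<2$, then $N'=Z'$, the cost is at most $C(\De^2+\beta^2)$, and $\beta$ is 0 from then until the next death level. Therefore
\[ \EE(y)\le CS(y)+C\sum_{n:\,z_n\ge y}2^n. \]
When the last sum is not empty it is at most $Cw(y)$, by (\ref{w1}). So (G1), (G2) and (\ref{w2}) give (S3).

Thus the scheme is $A'$--sparse, where $A'$ depends only on $X$. By Lemma \ref{sparse} such schemes have bounded size. If $N_0$ exceeds this bound, then $p(N_0)\le1/2$.\qed

\section{Proofs of Theorems \ref{cases} and \ref{cauchy}}\label{sec5}

\noindent{\bf Proof of Theorem \ref{cases}\ \ } I. By (\ref{thin}), $w(y)\le C(i(y)+1)$. So in an admissible scheme
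\[ j+\EE(y_j)\le C_1(i(y_j)+1)\qquad\text{for all }j. \]
Let $B=8C_1$ and suppose $N(1)\ge B$. Let $j_0$ be the first removal after which $N<B$. Until then each $\ga_i\le3/2$ costs at least $B/4$. So for $j\le j_0$, at most $(i(y_j)+1)/2$ of the factors of $\Pi(y_j)$ are this small, and $\Pi(y_j)\ge ce^{cj}$. Hence $N(1)\le B+\sum_{j\le j_0}1/\Pi(y_j)\le C$, and $\Ga<\ff$.

\medskip
If (\ref{BH}) holds, the local times are continuous and $R_t$ contains an interval. So in II and III we may assume that (\ref{BH}) fails. Let $b_i=s(x_i)-s(x_{i-1})$. Since $s(x_i)^{1/2}\le\sum_{l\le i}b_l^{1/2}$, we have $\sum(2^{-i}b_i)^{1/2}=\ff$.

Fix a small $\ep>0$ and start from any $N(1)\ge1$. As long as the value $N$ before $x_i$ is at least $\ep b_i$, take $\ga_i=2-(\ep b_i/N)^{1/2}$. This costs at most $2\ep b_i$, and it reduces $(2^{-i}N(x_i))^{1/2}$ by at least $c(\ep2^{-i}b_i)^{1/2}$. So there is a first $i$ with $N<\ep b_i\le\ep s(x_i)$. Take $\ga_l=1$ for $l\ge i$. Then $\EE(y)\le2\ep s(y)$ for $y\ge x_i$. It remains to remove $\lceil N\rceil$ units.

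II. Remove them all at $x_i$. Since $g$ is bounded, this costs at most $C\ep s(x_i)$. The scheme is admissible, so $\Ga=\ff$.

III. By I we may assume that (\ref{thin}) fails, that is, $\limsup_{y\to0}w(y)/i(y)=\ff$. The hypothesis on $K$ gives $i(y')-i(y)\le Cs(y')/s(y)$ for $y'\le y\le x_i$. So, wherever the removals are made,
\[ \EE(y')-\EE(y)\le CN+C\ep\big(s(y')-s(y)\big),\qquad y'\le y\le x_i. \]
Choose $x_i>y_1>\cdots>y_{\lceil N\rceil}$ successively so that
\[ w(y_j)\ge\EE(x_i)+Ni(y_j)+CN+\sum_{l<j}g(y_l), \]
and remove $N/\lceil N\rceil$ at each of these points. Then (\ref{adm}) holds, so $\Ga=\ff$.\qed

\noindent{\bf Proof of Theorem \ref{cauchy}\ \ } We include any drift of $W$ in $Y$. The characteristic exponents satisfy ${\rm Re}\,\psi_Y(\lambda)\asymp|\lambda|$, $|{\rm Im}\,\psi_Y(\lambda)|\asymp|\lambda|\log|\lambda|$ and $\psi_W(\lambda)=o(|\lambda|)$ at infinity. Hence
\[ {\rm Re}\,\frac1{1+\psi_X}\asymp\frac1{|\lambda|\log^2|\lambda|},\qquad\frac1{1+\psi_X}-\frac1{1+\psi_Y}=o\Big(\frac1{|\lambda|\log^2|\lambda|}\Big). \]
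Since $X$ has unbounded variation, the first relation shows that 0 is regular for $\{0\}$. By Fourier inversion it also gives $\ka(x)\asymp(\log1/|x|)^{-1}$. So $K(y)\asymp1/s(y)$ near 0, (\ref{BH}) fails, and Theorem \ref{cases}, III applies. Since $Y$ has no positive jumps, $u_Y(0)-u_Y(x)=O(x)$ for $x>0$. The second relation then gives $h(x)=o(\ka(x))$ as $x\downarrow0$. Thus $m(x)=h(x)$ and $\ka(x)=h(-x)$ for small $x>0$.

Let $\bar\nu(x)=\nu(x,\ff)$. It suffices to show that for small $y$,
\begin{equation}\label{Mnu}
\frac{cy\bar\nu(y)}{\log^2(1/y)}\le M(y)\le C\int_0^y(1+\bar\nu(a))\,da.
\end{equation}
The process has unbounded variation and summable positive jumps, so it creeps upwards \cite{Mi}. Its ladder height process therefore has a positive drift, and $\sup_{t<\ze}X_t$ has a density $f$ that is bounded above and below on $[0,1]$; see \cite[Theorems III.5 and VI.19]{Be}. Let $I=\inf_{t<\ze}X_t$. By the compensation formula and the Wiener--Hopf factorization, the probability that $X$ first passes above $x$ before $\ze$, with overshoot greater than $y\ge0$, is
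\begin{equation}\label{over}
\int_0^xf(x-a)\,E\bar\nu(a+y-I)\,da.
\end{equation}
Taking $y=0$, and adding $P(\sup_{t<\ze}X_t\le x)\le Cx$, gives the upper bound in (\ref{Mnu}).

Since $X\ge Y$, the formula for the infimum of $Y$ in terms of its scale function \cite[Chapter VII]{Be} gives $P(I\ge-y)\ge c/\log(1/y)$. So for $y\le x\le1$, (\ref{over}) is at least $cy\bar\nu(3y)/\log(1/y)$. After such an overshoot the process misses $x$ with probability at least $\inf_{z\ge y}h(-z)\ge c/\log(1/y)$. Hence, for small $y$, $m(x)\ge cy\bar\nu(3y)/\log^2(1/y)$ for all $|x|\ge y$. This is then a lower bound for $M(3y)$, which completes the proof of (\ref{Mnu}).\qed

\end{document}
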